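\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\P{\mathbb P}\def\E{\mathbb E}
\def\bP{\mathbf P}\def\bE{\mathbf E}\def\C{\mathscr C}
\def\d{\mathrm d}\def\e{\mathrm e}\def\eps{\varepsilon}

\title{\bf Phase Coexistence and Failure of the Asymptotic Log-Harnack Inequality for Stochastic Reaction-Diffusion Systems on the Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An explicit bounded smooth vector field $b$ on $\R^2$ is constructed such that the stochastic heat equation on the real line, with drift $b$ and additive space-time white noise, has two invariant probability measures. Both are translation invariant and have moments of all orders. So the analogue of the positive rates conjecture is false for two-component reaction-diffusion systems. The two phases persist for all sufficiently small Lipschitz noise coefficients and perturbations of the drift, which may have infinite memory. As applications, the Markov semigroup satisfies no asymptotic log-Harnack inequality and, for non-degenerate additive noise, is nowhere asymptotically strong Feller.
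\end{abstract}

\section{Introduction}

A semi-linear SPDE on a bounded interval, with Lipschitz coefficients and non-degenerate noise, is strong Feller and irreducible \cite{PZ}. Hence it has at most one invariant probability measure. When the strong Feller property is lost, uniqueness can often be recovered from the asymptotically strong Feller property \cite{HM} or from the asymptotic log-Harnack inequality \cite{Xu}. Bao, Wang and Yuan \cite{BWY} proved this inequality for systems with infinite memory and showed that it implies uniqueness. Their theorem on SPDEs needs neither dissipativity of the nonlinearity nor small Lipschitz constants, but the linear part must have discrete spectrum. Thus an infinite past with exponentially fading influence creates no new equilibria. We ask whether an infinite line can.

In one space dimension, local interactions and non-degenerate noise are generally expected to allow at most one stationary state. For lattice systems with finitely many states this was the \emph{positive rates conjecture}. G\'acs \cite{G86,G01} refuted it with a very large automaton which simulates itself; see also \cite{Gray}. The search for a simple one-dimensional system with long-range order has continued, see \cite{Muk,SL}. To our knowledge, G\'acs's construction has not been carried over to a translation invariant equation in continuous space.

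For SPDEs on $\R$, existence of invariant measures is studied in \cite{EH}, and uniqueness is proved in \cite{SZZ} for strictly monotone drifts. For scalar gradient equations with a coercive potential and short-range interaction, the reversible measure is unique \cite{BDV}. The examples of non-uniqueness for one-dimensional reaction-diffusion equations that we know use a long-range operator \cite{BDV}, a noise vanishing at an absorbing state \cite{KKMS}, or solutions growing exponentially in space (see \cite[Section 1.1]{BDV}).

In this paper we show that none of these features is needed. For an explicit $b\in C_b^\infty(\R^2;\R^2)$, which commutes with the exchange of the two coordinates, the equation
\begin{equation}\label{basic}
\partial_tu=\tfrac12\partial_x^2u+b(u)+\eps\dot W,\qquad x\in\R,
\end{equation}
breaks this symmetry for all small $\eps>0$. As for the automata of Toom \cite{Toom} and G\'acs, the two phases survive small perturbations which favour one of them.

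The mechanism involves no self-simulation. Write $u=(p,m)$. The larger component is produced at unit rate until it exceeds a large multiple of the smaller one, and both decay slowly. In a pure phase the smaller component is near zero, so the solution does not grow. At an interface both components are present and production continues. After time $t$ they have size $t$ on an interval of length $\sqrt t$, whereas the fluctuations have size $t^{1/4}$. There $p-m$ is essentially a heat potential of its own past signs, so the system takes an almost error-free majority vote on a growing scale. A droplet of length $\ell$ is outvoted in a time of order $\ell^2$, and then the amplitude decays.

Section 2 states the main result and derives its applications. In Section 3 we organize the large values of the noise into isolated islands. This is the method of sparse sets of \cite{G86,GR}, in a form close to \cite{DRS}. Section 4 contains the main step, a deterministic induction which confines the wrong phase to neighbourhoods of the islands. Moment bounds and invariant measures are obtained in Section 5, and well-posedness is treated in the Appendix.

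\section{Phase coexistence and applications}

Fix a smooth non-decreasing $\varphi:\R\to[0,1]$ with $\varphi(s)+\varphi(-s)=1$ and $\varphi=1$ on $[1,\infty)$. For $\kappa\in(0,1)$, put
$$\Lambda=7/\kappa,\qquad \langle m\rangle=\sqrt{1+m^2},\qquad \psi(s)=\varphi(-2s-1)-\kappa\varphi(2s-1),$$
and define $b=(b_1,b_2)$ by
\begin{equation}\label{drift}
b_1(p,m)=\varphi(p-m)\,\varphi\big(\Lambda\langle m\rangle-p\big)+\psi(p),\qquad b_2(p,m)=b_1(m,p).
\end{equation}
This field is bounded together with all its derivatives. It vanishes at $e_+=(p_*,0)$ and $e_-=(0,p_*)$, where $p_*\in(\Lambda-1,\Lambda+1)$ solves $\varphi(\Lambda-p_*)=\kappa$. We always write $v=p-m$. The following properties are immediate from \eqref{drift}.
\begin{enumerate}
\item[({\bf B1})] $-\kappa\le b_i\le2$. Moreover, $b_1\ge1$ if $p\le-1$, and $b_2\ge1$ if $m\le-1$.
\item[({\bf B2})] If $p\le\Lambda\langle m\rangle-1$ and $m\le\Lambda\langle p\rangle-1$, then $b_1+b_2\ge1-2\kappa$.
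\item[({\bf B3})] If $m\ge1$ and $p\le\Lambda\langle m\rangle-1$, then $b_1-b_2\ge1-2\cdot1_{\{v<1\}}$.
\item[({\bf B4})] If $m\ge1$, then $b_2\le1_{\{v<1\}}-\kappa$. If $p\ge\Lambda\langle m\rangle+1$, then $b_1=-\kappa$.
\end{enumerate}

For $r>0$, let $\C_r$ be the space of continuous $\eta:(-\infty,0]\to\R^2$ with $\|\eta\|_r:=\sup_{\theta\le0}\e^{r\theta}|\eta(\theta)|<\infty$, as in \cite{BWY}. Let $\dot W$ be an $\R^2$-valued space-time white noise. We consider
\begin{equation}\label{spde}
\partial_tu(t,x)=\tfrac12\partial_x^2u(t,x)+b(u(t,x))+g(u_t(\cdot,x))+\sigma(u_t(\cdot,x))\dot W(t,x)
\end{equation}
for $t>0$ and $x\in\R$, where $u_t(\theta,x)=u(t+\theta,x)$. Our assumptions are as follows.
\begin{enumerate}
\item[({\bf H1})] $g:\C_r\to\R^2$ and $\sigma:\C_r\to\R^2\otimes\R^2$ are Lipschitz continuous.
\item[({\bf H2})] $|g(\eta)|\le\eps$ and $\|\sigma(\eta)\|\le\eps$ for all $\eta\in\C_r$, where $\|\cdot\|$ is the operator norm.
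\end{enumerate}
No symmetry is required, and the Lipschitz constants are arbitrary.

The state space $E$ consists of the continuous $\xi:(-\infty,0]\times\R\to\R^2$ for which $\e^{r\theta}(1+|x|)^{-1}\xi(\theta,x)$ vanishes at infinity. With the corresponding weighted supremum norm it is a separable Banach space. By Theorem \ref{wp}, $P_tf(\xi)=\E f(u_t^\xi)$ defines a Feller semigroup on $E$.

\begin{defn}[\cite{Xu,BWY}]
$P_t$ satisfies an asymptotic log-Harnack inequality if there are measurable $\Phi,\Psi_t:E\times E\to(0,\infty)$, with $\Psi_t\downarrow0$ as $t\uparrow\infty$, such that
$$P_t\log f(\xi)\le\log P_tf(\xi')+\Phi(\xi,\xi')+\Psi_t(\xi,\xi')\|\nabla\log f\|_\infty$$
for all $t>0$, all $\xi,\xi'\in E$ and all bounded positive $f$ with Lipschitz logarithm.
\end{defn}

\begin{thm}\label{main}
There is an absolute constant $\kappa_0>0$ with the following property. For any $\kappa\in(0,\kappa_0]$ and $\alpha\in(0,\frac12)$, there exists $\eps>0$ such that {\rm({\bf H1})} and {\rm({\bf H2})} imply the assertions below.
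\begin{enumerate}
\item[$({\bf1})$] {\bf(Stability of both phases)} The solution with constant initial value $e_\pm$ satisfies
$$\inf_{t,x}\P\big(\pm v(t,x)\ge1\big)\ge1-\alpha,\qquad \sup_{t,x}\E|u(t,x)|^j<\infty\quad\text{for all }j\ge1.$$
\item[$({\bf2})$] {\bf(Phase coexistence)} $P_t$ has two distinct invariant probability measures $\mu_\pm$. They are invariant under spatial translations, and
$$\mu_\pm\big(\pm(\xi_1-\xi_2)(0,0)\ge1\big)\ge1-\alpha,\qquad \int_E|\xi(0,0)|^j\,\mu_\pm(\d\xi)<\infty\quad\text{for all }j\ge1.$$
\item[$({\bf3})$] {\bf(No asymptotic log-Harnack inequality)} $P_t$ satisfies no asymptotic log-Harnack inequality.
\item[$({\bf4})$] {\bf(No asymptotically strong Feller point)} If $\sigma$ is a constant invertible matrix, then every invariant probability measure has full support, and $P_t$ is asymptotically strong Feller, in the sense of \cite{HM}, at no point of $E$.
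\end{enumerate}
\end{thm}

\begin{rem}
For $g=0$ and $\sigma=\eps I$, the marginals of $\mu_\pm$ at $\theta=0$ are distinct invariant measures of \eqref{basic}. Replacing $u$ by $u/\eps$ gives an example with unit noise. On any bounded interval with Dirichlet conditions, the same equation satisfies the asymptotic log-Harnack inequality and has at most one invariant probability measure, by \cite[Theorem 5.1]{BWY}.
\end{rem}

\begin{rem}
The proof uses the unboundedness of the values of $u$, and $b$ points outwards along the positive diagonal $p=m$. We do not settle whether coexistence can occur for a drift of the form $-u+F(u)$ with $F$ bounded. Nor do we obtain a new counterexample with finitely many states.
\end{rem}

Assertions ({\bf1}) and ({\bf2}) are proved in Sections 3--5. The other two follow from them.

\begin{proof}[Proof of Theorem \ref{main}, {\rm({\bf3})} and {\rm({\bf4})}]
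({\bf3}) We may symmetrize $\Phi$ and $\Psi_t$. By \cite[Theorem 2.1(3)]{BWY}, the inequality then allows at most one invariant probability measure, which contradicts ({\bf2}).

({\bf4}) Let $\mathscr W_T$ be the space of continuous $w:[0,T]\times\R\to\R^2$ with $w(0,\cdot)=0$ such that $w/(1+|x|)$ vanishes at infinity. The stochastic convolution is a centred Gaussian element of $\mathscr W_T$. Its Cameron--Martin space contains the dense set $C_c^\infty((0,T]\times\R;\R^2)$, so its law has full support. By Gronwall's lemma, the solution is a continuous function of the stochastic convolution. Reading the mild equation as a formula for that convolution, we see that every path in $\xi(0,\cdot)+\mathscr W_T$ lies in the support of the solution.

Given $\xi,\xi'\in E$, take the path which interpolates linearly from $\xi(0,\cdot)$ to $\xi'(1-T,\cdot)$ on $[0,1]$ and equals $\xi'(t-T,\cdot)$ for $t\in[1,T]$. Its segment at time $T$ tends to $\xi'$ in $E$ as $T\to\infty$. So, for every non-empty open $O$ and every $\xi$, we have $P_T(\xi,O)>0$ for all large $T$. Hence every invariant probability measure charges $O$.

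By ({\bf2}) and the ergodic decomposition, there are two distinct ergodic invariant measures. By \cite[Theorem 3.16]{HM}, a Markov semigroup on a Polish space is not asymptotically strong Feller at any point belonging to the supports of two such measures.
\end{proof}

\section{Sparse decomposition of the noise}

For $z=(t,x)$ and $z'=(t',x')$, let $d(z,z')=|t-t'|^{1/2}\vee|x-x'|$. Write $B(z,L)$ for the open $d$-ball, and set
$$S_L(z)=[t-L^2,t]\times[x-L,x+L],\qquad R_L(z)=[t-13L^2,t]\times[x-AL,x+AL],$$
with $A$ chosen below. Let $G_s$ be the heat kernel of $\frac12\partial_x^2$. Let $\beta$ be a standard Brownian motion on an auxiliary probability space, with probability $\bP$ and expectation $\bE$. The \emph{backward path} from $z$ is $X_s=(t-s,x+\beta_s)$. The noise $W$ is frozen under $\bE$.

We now fix the constants. The function
$$\Theta(c)=\int_0^1\bP(\beta_s\ge cs/2)\,\d s,\qquad c>0,$$
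is smaller than $\frac12$ and tends to $0$ at infinity. Put $\gamma=\frac14\wedge(\frac12-\Theta(\frac1{16}))$ and $c_2=3/\sqrt\gamma$. Choose $c_1$ with $\Theta(c_1)\le\gamma/4$, and an integer $A\ge8+3c_1+c_2$. Let
$$A_1=A+10,\quad K_1=2A_1+100,\quad K=1700K_1,\quad Q=10^4K,\quad q=1/Q.$$
With $G^A$ the Dirichlet heat kernel of $(-A+2,A-2)$, define for $c\in(0,1)$
$$\delta(c)=\tfrac12c^2\min\big\{G_s^A(x,y):\ c\le s\le9,\ |x|,|y|\le A-3\big\}\in(0,c),$$
and set
$$\delta_1=\delta(q^3/8),\qquad\delta_2=\delta(\delta_1),\qquad\kappa_0=\delta_2/16.$$
All these constants are absolute. Fix $\kappa\le\kappa_0$, so that $\kappa\le q^2/200$ and $\Lambda\delta_2\ge112$. Finally, put
$$\omega=\frac{\kappa q^2}{160\Lambda},\qquad L_k=\kappa^{-1/2}Q^k,\qquad \ell_n=L_{n(n+3)/2},\qquad k,n\ge0.$$
Then $\ell_{n+1}/\ell_n=Q^{n+2}$. We assume ({\bf H1}) and ({\bf H2}) with $\eps\le\omega/30$. In the rest of this section, $c$ and $C$ denote positive constants which may depend on $\kappa$, but not on $\eps$, $r$, $g$ or $\sigma$.

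From now on, $u=(p,m)$ is the solution with initial value $e_+$. We switch off $g$ and $\sigma$ at negative times. Since $b(e_+)=0$, equation \eqref{spde} then holds on the whole plane. For $f\in L^2(\R^2;\R^2)$, put
$$M(f)=\int_0^\infty\!\!\int_\R f(s,y)\cdot\sigma(u_s(\cdot,y))W(\d s,\d y).$$

Take a smooth $\chi$, supported in $B(0,1)$ and equal to $1$ near the origin. Let
$$G^{(L)}(t,x)=1_{\{t>0\}}G_t(x)\chi(t/L^2,x/L).$$
Then $(\partial_t-\frac12\partial_x^2)G^{(L)}$ is the Dirac mass at the origin minus a smooth function $H^{(L)}$, and $H^{(L)}(t,x)=L^{-3}H^{(1)}(t/L^2,x/L)$. Let $Z^L$ and $Y^L$ be the continuous fields obtained by convolving $\sigma\dot W$ with $G^{(L)}$ and $H^{(L)}$. In the sense of distributions,
\begin{equation}\label{pde}
(\partial_t-\tfrac12\partial_x^2)(u-Z^L)=b(u)+g+Y^L.
\end{equation}

\begin{defn}
A point $z$ is \emph{$L$-noisy} if $L^{-2}|Z^L(z)|+|Y^L(z)|>\omega/30$. Let $D_0$ be the set of $L_0$-noisy points. Let $D_{n+1}$ consist of
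\begin{itemize}
\item the points which are $L_k$-noisy for some $L_k\in(\ell_n,\ell_{n+1}]$;
\item the points $z\in D_n$ such that $10\ell_n<d(z,z')<\ell_{n+1}$ for some $z'\in D_n$.
\end{itemize}
A set is \emph{$k$-clean} if it misses $D_n$ for every $n$ with $\ell_n\ge L_k$. We put
$$I_n=D_n\setminus D_{n+1},\qquad N_n=\bigcup_{z\in I_n}B(z,K\ell_n),\qquad N^k=\bigcup_{n:\,\ell_n<L_k}N_n,\qquad N=\bigcup_nN_n.$$
\end{defn}

The sets $D_n$ are open, and a $k$-clean set contains no $L_k$-noisy point. By construction,
\begin{equation}\label{sep}
z,z'\in I_n,\quad d(z,z')<\ell_{n+1}\quad\Longrightarrow\quad d(z,z')\le10\ell_n.
\end{equation}

\begin{thm}\label{sparse}
Let $\alpha\in(0,1)$. If $\eps$ is small enough, the following assertions hold.
\begin{enumerate}
\item[$({\bf1})$] For all $k$ and $t$, and every interval $I$ of length $L_k$,
$$|\{x\in I:(t,x)\in N^k\}|\le10^{-3}L_k.$$
\item[$({\bf2})$] Almost surely, for every $z$, the box $R_{L_k}(z)$ is $k$-clean for all large $k$.
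\item[$({\bf3})$] For every $z$, we have $z\notin N$ outside an event of probability at most $\alpha$.
\item[$({\bf4})$] For all $j,k$ and $z$, outside an event of probability at most $C_jL_k^{-j}$, the box $R_{L_k}(z)$ contains no $L_k$-noisy point and $|N\cap S_{L_k}(z)|\le\omega^2L_k^3$.
\end{enumerate}
\end{thm}

Since $\sigma$ depends on the solution, distant noisy points need not be independent. We use exponential supermartingales instead. By ({\bf H2}),
$$\mathscr E(f)=\exp\big(M(f)-\tfrac12\eps^2\|f\|_2^2\big)$$
has expectation at most $1$. For an event $F$ and a Borel set $U\subset\R^2$, let $\pi_U(F)$ be the infimum of $\sum_ia_i$ over all countable families with $a_i\ge0$, $f_i=0$ outside $U$, and $1_F\le\sum_ia_i\mathscr E(f_i)$ almost surely.

Then $\P(F)\le\pi_U(F)$. The quantity $\pi_U(F)$ is monotone and countably subadditive in $F$, and decreases when $U$ grows. Since $\mathscr E(f)\mathscr E(f')=\mathscr E(f+f')$ for disjointly supported $f$ and $f'$,
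\begin{equation}\label{prod}
\pi_{U\cup U'}(F\cap F')\le\pi_U(F)\,\pi_{U'}(F')\qquad\text{if }U\cap U'=\emptyset.
\end{equation}
The exponential Chebyshev inequality gives
\begin{equation}\label{cheb}
\pi_U(|M(f)|>h)\le2\exp\Big(-\frac{h^2}{2\eps^2\|f\|_2^2}\Big)\qquad\text{if }f=0\text{ outside }U.
\end{equation}

\begin{lem}\label{rec}
For $L\ge1$ and $z\in\R^2$,
\begin{equation}\label{noisy}
\pi_{B(z,2L)}\big(B(z,L)\text{ contains an $L$-noisy point}\big)\le C\e^{-cL^3/\eps^2}.
\end{equation}
Moreover, for any $\zeta\in(0,1)$ and all sufficiently small $\eps$,
$$\pi_n:=\sup_z\pi_{B(z,3\ell_n)}\big(D_n\cap B(z,\ell_n)\ne\emptyset\big)\le\zeta^{(3/2)^n},\qquad n\ge0.$$
\end{lem}

\begin{proof}
Each component of $L^{-2}Z^L(z')$ and of $Y^L(z')$ has the form $M(f_{z'})$, with $f_{z'}$ supported in $B(z',L)$. By scaling and the usual $L^2$ estimates for the heat kernel,
$$\|f_{z'}\|_2^2\le CL^{-3},\qquad\|f_{z'}-f_{z''}\|_2^2\le CL^{-4}d(z',z'').$$
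Chain along $2^{-i}L$-nets of $B(z,L)$ with at most $C8^i$ points. If the ball contains a noisy point, then a value on the coarsest net exceeds $c$, or an increment of some level $i$ exceeds $c2^{-i/4}$. By \eqref{cheb}, the left side of \eqref{noisy} is at most $\sum_iC8^i\exp(-c2^{i/2}L^3/\eps^2)$. This proves \eqref{noisy}, and in particular $\pi_0\le C\e^{-c/\eps^2}$.

Cover $B(z,2\ell_{n+1})$ by $CQ^{3(n+2)}$ balls of radius $\ell_n$ centred in it. Suppose that $D_{n+1}$ meets $B(z,\ell_{n+1})$. Then either this ball contains an $L_k$-noisy point with $L_k\in(\ell_n,\ell_{n+1}]$, or $D_n$ meets two of the covering balls whose centres are more than $8\ell_n$ apart. By \eqref{noisy} and \eqref{prod},
$$\pi_{n+1}\le C\ell_{n+1}^3\e^{-c\ell_n^3/\eps^2}+CQ^{6(n+2)}\pi_n^2.$$
We may assume that $\zeta$ is so small that $2CQ^{6(n+2)}\zeta^{(3/2)^n/2}\le1$ for all $n$. For small $\eps$, we have $\pi_0\le\zeta$, and the first term is at most $\frac12\zeta^{(3/2)^{n+1}}$ for all $n$. The claim follows by induction.
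\end{proof}

\begin{proof}[Proof of Theorem \ref{sparse}]
({\bf1}) By \eqref{sep}, two points of $N_n$ are either at most $(2K+10)\ell_n$ apart or more than $\ell_{n+1}/2$ apart. So the measure in question is at most
$$\sum_{n:\,\ell_n\le qL_k}(2K+10)\ell_n\Big(1+\frac{2L_k}{\ell_{n+1}}\Big)\le3(2K+10)qL_k\le10^{-3}L_k.$$

({\bf2}) By Lemma \ref{rec} and the Borel--Cantelli lemma, $D_n$ misses $B(0,2A\ell_n)$ for all large $n$. For fixed $z$ and large $k$, this ball contains $R_{L_k}(z)$ whenever $\ell_n\ge L_k$.

({\bf3}) If $z\in N_n$, then $D_n$ meets $B(z,K\ell_n)$. The union of these events has probability at most $C\sum_n\pi_n$, which is below $\alpha$ for small $\zeta$.

({\bf4}) Write $L=L_k$. The claim on noisy points follows from \eqref{noisy}. If $\ell_n>\sqrt L$, then $N_n$ misses $S_L(z)$ outside an event of probability at most $C(1+L/\ell_n)^3\pi_n\le C\ell_n^3\pi_n$. These probabilities sum to at most $CL^{-j}\sum_n\ell_n^{3+2j}\pi_n\le C_jL^{-j}$.

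Now let $\ell_n\le\sqrt L$. Tile the plane by rectangles of size $\ell_n^2\times\ell_n$. At most $C(L/\ell_n)^3$ tiles meet $S_L(z)$. Call a tile marked if $D_n$ meets the ball of radius $(K+1)\ell_n$ about its centre. Every tile which meets $N_n$ is marked. The event that a given tile is marked has $\pi_U\le C\pi_n$, where $U$ is the concentric ball of radius $(K+4)\ell_n$.

Colour the tiles with $C$ colours so that tiles of one colour have disjoint sets $U$. Let $\nu$ count the marked tiles of a given colour which meet $S_L(z)$. Expanding $2^\nu$ over subsets of tiles and using \eqref{prod}, we get
$$\E2^\nu\le\exp\big(C\pi_n(L/\ell_n)^3\big).$$
If $|N_n\cap S_L(z)|>2^{-n-1}\omega^2L^3$, then $\nu>c2^{-n}(L/\ell_n)^3$ for some colour. For small $\zeta$, chosen independently of $j$, this event has probability at most
$$C\exp\big(-c2^{-n}(L/\ell_n)^3\big)\le C\e^{-cL},$$
because $2^n\le\ell_n\le\sqrt L$. Summing over $n$ completes the proof.
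\end{proof}

In the next section the equation enters only through the following lemma.

\begin{lem}\label{rep}
Suppose that $R_L(z_0)$ contains no $L$-noisy point. Let $X$ be the backward path from $z\in R_L(z_0)$, and let $T$ be a stopping time up to which $X$ stays in $R_L(z_0)$. Then, for each component $u^{(i)}$ of $u$,
\begin{equation}\label{ito}
\Big|u^{(i)}(z)-\bE\Big[u^{(i)}(X_T)+\int_0^Tb_i(u(X_s))\,\d s\Big]\Big|\le\omega L^2.
\end{equation}
\end{lem}

\begin{proof}
Let $U=u-Z^L$, and let $f$ be the right side of \eqref{pde}. Apply It\^o's formula to mollifications of $U$. Since $U$ is continuous, $f$ is locally bounded and $X_s$ has a density in space, we may pass to the limit and obtain $U(z)=\bE[U(X_T)+\int_0^Tf(X_s)\d s]$. As $T\le13L^2$, the left side of \eqref{ito} is at most $\frac{2\omega}{30}L^2+13L^2(\frac\omega{30}+\eps)\le\omega L^2$.
\end{proof}

\section{Erosion of droplets}

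\begin{thm}\label{confine}
Let $\eps$ be as in Theorem \ref{sparse}. Almost surely, $v\ge1$ on $\R^2\setminus N$.
\end{thm}

We begin with a probabilistic form of the standard non-degeneracy estimate for the obstacle problem.

\begin{lem}\label{core}
Let $w$ be continuous on $S_\rho(z)$ with $w\le h+c\rho^2/2$, where $c>0$. Let $T$ be the first time $s$ at which $w(X_s)\le h$, or $s=\rho^2$, or $|\beta_s|=\rho$. Then $\bE[w(X_T)-cT]\le h$.
\end{lem}

\begin{proof}
On $F=\{w(X_T)>h\}$ we have $T+\beta_T^2\ge\rho^2$. Since $\bE\beta_T^2=\bE T$, this gives $\bE T\ge\frac12\rho^2\bP(F)$. On the other hand, $\bE w(X_T)\le h+\frac12c\rho^2\bP(F)$.
\end{proof}

The next lemma is the core of the paper. It says that the plus phase persists and spreads at scale $L$ unless $m$ reaches the size $L^2$. No upper bound on $p$ is assumed.

\begin{lem}\label{key}
Let $k\ge0$, $L=L_k$, $z_0=(t_0,x_0)$ and $z'=(t_0-6L^2,x')$ with $|x'-x_0|\le L$. Assume that
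\begin{enumerate}
\item[{\rm(a)}] $R_L(z_0)$ is $k$-clean;
\item[{\rm(b)}] $|m|\le L^2$ and $p\ge-L^2$ on $R_L(z_0)$;
\item[{\rm(c)}] $v\ge1$ on $S_L(z')\setminus N^k$.
\end{enumerate}
Then $v\ge1$ on $S_L(z_0)\setminus N^k$.
\end{lem}

\begin{proof}
We use induction on $k$. Move $z_0$ to the origin, and divide lengths by $L$ and times and amplitudes by $L^2$. The rescaled functions and sets keep their names, and $b_i$ denotes the value of the original drift at the corresponding point. The box becomes $R=[-13,0]\times[-A,A]$. On it $|m|\le1$, $p\ge-1$ and $v\ge-2$, and \eqref{ito} holds with error at most $\kappa$. The original amplitude $1$ becomes
$$\lambda:=L^{-2}\le\kappa.$$
We have to show that $v\ge\lambda$ on $S_1(0)\setminus N^k$.

\medskip\noindent{\bf Step 1. Lower bounds.}
Apply Lemma \ref{core} to $w=-p$ and to $w=-m$, with $h=\lambda$, $c=1$ and $\rho=2$. By ({\bf B1}) and \eqref{ito},
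\begin{equation}\label{low}
p,m\ge-2\kappa\qquad\text{on }[-9,0]\times[-A+2,A-2].
\end{equation}
Let $w\in\{p,m\}$, $c\in\{q^3/8,\delta_1\}$ and $t_1\ge-9$. We claim that
\begin{equation}\label{spread}
\begin{gathered}
\text{if }\ |\{x:\ |x|\le A-3,\ w(t_1,x)\ge c\}|\ge c,\\
\text{then }\ w\ge\delta(c)\ \text{ on }[t_1+c,0]\times[-A+3,A-3].
\end{gathered}
\end{equation}
Indeed, stop the backward path when it reaches the time $t_1$ or leaves $(-A+2,A-2)$. By \eqref{low}, $\bE w(X_T)\ge2\delta(c)-2\kappa$. Since $b_i\ge-\kappa$ and $T\le9$, \eqref{ito} gives $w\ge2\delta(c)-12\kappa\ge\delta(c)$.

\medskip\noindent{\bf Step 2. Growth when both components are present.}
Suppose that $k=0$, or that $p\wedge m\ge\delta_2$ on $[-5,0]\times[-5,5]$. We show that $v\ge\frac12$ on $S_1(0)$.

In both cases, $\Lambda\langle m\rangle$ and $\Lambda\langle p\rangle$ are at least $7L^2$ on this rectangle, in the original units. At points where the rescaled sum $p+m$ is below $5$, we have $p,m\le6$ by \eqref{low}. So ({\bf B2}) applies there.

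Let $z\in S_1(0)$ and $T=4\wedge\inf\{s:|\beta_s|=4\}$. Doob's inequality gives $\bE T\ge3$. Use \eqref{ito} at the minimum of $T$ and the hitting time of $\{p+m\ge5\}$. If this set is hit first, the terminal value already exceeds $T$. Hence
$$(p+m)(z)\ge(1-2\kappa)\bE T-6\kappa\ge\tfrac52.$$
Since $m\le1$, we get $v(z)\ge\frac12$. This settles the case $k=0$. From now on $k\ge1$, and the lemma is assumed for $k-1$.

\medskip\noindent{\bf Step 3. The first time that $m$ is large at the previous scale.}
Let
$$\tau=\inf\Big\{t\in[-8,0]:\ \max_{|x|\le A-5}m(t,x)\ge q^2\Big\},\qquad\inf\emptyset=\infty.$$
We claim that, if $\tau\le0$, then
\begin{equation}\label{halo}
m\ge\delta_1\qquad\text{on }H:=[\tau-q^2/8,0]\times[-A+3,A-3].
\end{equation}
It is important that $H$ begins before $\tau$.

Take $|x|\le A-5$ with $m(\tau,x)\ge q^2$. Let
$$F=\{y:\ |y-x|\le1,\ m(\tau-q^2/4,y)\ge q^2/8\},\qquad T=\tfrac{q^2}4\wedge\inf\{s:|\beta_s|=1\}.$$
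We have $\bP(T<q^2/4)\le3q^4/16\le q^2/16$ and $G_{q^2/4}\le1/q$. Since $m\le1$ and $b_2\le2$, \eqref{ito} yields
$$q^2\le\frac{q^2}{16}+\frac{q^2}8+\frac{|F|}q+\frac{q^2}2+\kappa.$$
So $|F|\ge q^3/4$, and \eqref{halo} follows from \eqref{spread} with $c=q^3/8$.

Suppose that $\tau\le-6$. By (c), \eqref{halo} and Theorem \ref{sparse}({\bf1}), at time $-6$ we have $p\ge m\ge\delta_1$ on a subset of $[-2,2]$ of measure at least $1$. By \eqref{spread}, $p\ge\delta_2$ on $[-5,0]\times[-5,5]$, and Step 2 finishes the proof. We therefore assume that $\tau>-6$.

\medskip\noindent{\bf Step 4. The sign before $\tau$.}
Write $N'=N^{k-1}$. There is a point $z_c=(t_c,x_c)$ such that
\begin{equation}\label{cluster}
\begin{gathered}
R_q(z)\text{ is $(k-1)$-clean whenever }R_q(z)\subset R\text{ and }d(z,z_c)>A_1q,\\
R\cap B(z_c,Kq)\subset N^k,\qquad R\cap N^k\subset N'\cup B(z_c,(K+10)q).
\end{gathered}
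\end{equation}
To see this, suppose first that $L_{k-1}=\ell_n$ for some $n$, and that $I_n$ has a point $z_c$ within distance $1$ of $R$. Since $\ell_{n+1}/L_k\ge Q>2A+2$, all such points lie within $10q$ of $z_c$, by \eqref{sep}. By (a), $D_n\cap R\subset I_n$. This gives \eqref{cluster}. In every other case $R$ is $(k-1)$-clean and $R\cap N^k=R\cap N'$, and we take $z_c=(100,0)$.

Call $z$ \emph{positive} if $v\ge\lambda$ on $S_q(z)\setminus N'$. Let
$$\Omega=\{(t,x):\ -7\le t\le0,\ t<\tau,\ |x|\le A-6\}.$$
For $z\in\Omega$, the definition of $\tau$ and \eqref{low} give $|m|\le q^2$ and $p\ge-q^2$ on $R_q(z)$. So the induction hypothesis provides the following rule.
\begin{quote}
If $z=(t,x)\in\Omega$, $d(z,z_c)>A_1q$, and $(t-6q^2,y)$ is positive for some $y$ with $|y-x|\le q$, then $z$ is positive.
\end{quote}

One of the intervals $[-7+\frac18,-7+\frac38]$ and $[-6-\frac14,-6]$ is at distance more than $(K+11)^2q^2$ from $t_c$. Denote it by $[s_0,s_0+\frac14]$. By (c) and \eqref{cluster}, $(t,x')$ is positive for every $t$ in this interval. Applying the rule $AQ$ times takes a time $6Aq\le\frac18$. Hence all points of
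$$\Omega_0=[s_0+\tfrac18,s_0+\tfrac14]\times[-A+6,A-6]$$
are positive.

Now let $z=(t,x)\in\Omega$ with $t\ge s_0+\frac18$ and $d(z,z_c)\ge2A_1q$. Walk backwards from $z$ in time steps $6q^2$ until $\Omega_0$ is reached, as follows. If $|x-x_c|>A_1q$ or $t<t_c$, keep the position fixed. Otherwise $t\ge t_c+4A_1^2q^2$. In that case, move by $q$ in each of the first $2A_1+1$ steps, to the left if $x\ge0$ and to the right if $x<0$, and then keep the position fixed. Since $4A_1^2-6(2A_1+1)>A_1^2$, the walk stays in $\Omega$ at distance more than $A_1q$ from $z_c$. By the rule, $z$ is positive. Thus
\begin{equation}\label{before}
v\ge\lambda\qquad\text{on }\big(\Omega\cap\{t\ge-6-\tfrac18\}\big)\setminus\big(N'\cup B(z_c,2A_1q)\big).
\end{equation}
By \eqref{cluster}, this proves the assertion at the points of $S_1(0)$ with $t<\tau$. It remains to treat the times $t\ge\tau$ when $\tau\le0$.

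\medskip\noindent{\bf Step 5. From the sign to a quantitative bound.}
At points of $H$ with $v<10$, we have $m\ge\delta_1\ge\lambda$ and $p\le11\le\Lambda\delta_1-\lambda$. So ({\bf B3}) applies there. Let $z\in H$, and let $T$ be a stopping time up to which $X$ stays in $H$. We claim that
\begin{equation}\label{vote}
v(z)\ge\bE\Big[v(X_T)\wedge1+T-2\int_0^T1_{\{v<\lambda\}}(X_s)\,\d s\Big]-2\kappa.
\end{equation}
This follows from \eqref{ito} at the minimum of $T$ and the hitting time of $\{v\ge10\}$, because the expression in brackets never exceeds $10$.

Let $J=[x_c-K_1q,x_c+K_1q]$ if $|\tau-t_c|^{1/2}\le(2A_1+1)q$, and let $J=\emptyset$ otherwise. Take $z=(\tau,x)$ with $|x|\le A-7$ and $x\notin J$, and let
$$T=\tfrac{q^2}8\wedge\inf\{s:|\beta_s|=100q\}.$$
Then $\bP(T<q^2/8)\le10^{-4}$. For $0<s\le T$, the point $X_s$ lies in $\Omega\setminus B(z_c,2A_1q)$. So $v(X_s)\ge-2q^2$, and by \eqref{before} we have $v(X_s)\ge\lambda$ unless $X_s\in N'$.

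Apply Theorem \ref{sparse}({\bf1}) at level $k-1$ to the intervals $x+[iq,(i+1)q]$, $i\in\mathbb Z$. This gives
$$\bP(X_s\in N')\le10^{-3}\big(1+2qG_s(0)\big)\le10^{-3}(1+q/\sqrt s).$$
The right side is at most $4\cdot10^{-3}$ at $s=q^2/8$, and its integral over $[0,q^2/8]$ is at most $10^{-3}q^2$. So \eqref{vote} yields
$$v(\tau,x)\ge-2q^2(10^{-4}+4\cdot10^{-3})+\frac{q^2}8(1-10^{-4})-2\cdot10^{-3}q^2-2\kappa\ge\frac{q^2}{10}.$$
Since $\tau>-8$, continuity gives $m(\tau,x)\le q^2$, and hence $v(\tau,x)\ge-2q^2$, for all $|x|\le A-7$. Therefore
\begin{equation}\label{start}
v(\tau,x)\ge\frac{q^2}{10}-3q^2\,1_J(x),\qquad|x|\le A-7.
\end{equation}

\medskip\noindent{\bf Step 6. Erosion after $\tau$.}
In the half-plane $\{t\ge\tau\}$, consider the relatively open sets
\begin{align*}
\Gamma_1&=\big\{|x|>A-7-c_2-c_1\sqrt{t-\tau}\big\},\\
\Gamma_2&=\big\{|x-x_c|<100K_1q+\tfrac1{16}\sqrt{t-\tau},\ \ \sqrt{t-\tau}<1600K_1q\big\},
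\end{align*}
with $\Gamma_2=\emptyset$ if $J=\emptyset$. The first allows for intrusions from the sides, and the second for the droplet over $J$. By the choice of $A$ and $K$, the set $\Gamma_1$ misses $S_1(0)$, and $\Gamma_2\subset B(z_c,Kq)$. In view of \eqref{cluster}, it suffices to prove that $v>\lambda$ on the compact set
$$\Sigma=\big([\tau,0]\times[-A+7,A-7]\big)\setminus(\Gamma_1\cup\Gamma_2).$$

Suppose not. Choose $z=(\tau+h,x)\in\Sigma$ with $v(z)\le\lambda$ and $h$ minimal. Then $h<6$, and $h>0$ by \eqref{start}.

We estimate the time spent by $X$ in $\Gamma_1\cup\Gamma_2$. Consider a half-line whose endpoint advances by $c\sqrt{t-\tau}$ between the times $\tau$ and $t$, and whose interior does not contain $x$ at time $\tau+h$. To lie in it at the path time $s$, the path must have moved towards it by at least $c(\sqrt h-\sqrt{h-s})\ge cs/(2\sqrt h)$. By Brownian scaling, the expected time spent there during $[0,h]$ is at most $h\Theta(c)$. Applying this to the two parts of $\Gamma_1$, we get
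$$\bE\int_0^h1_{\Gamma_1}(X_s)\,\d s\le2h\Theta(c_1)\le\gamma h/2.$$
We also claim that
\begin{equation}\label{occ}
\bE\int_0^h1_{\Gamma_2}(X_s)\,\d s\le(\tfrac12-\gamma)h,\qquad\bP(x+\beta_h\in J)\le\tfrac1{100}.
\end{equation}
We may assume that $J\ne\emptyset$. If $\sqrt h<1600K_1q$, the first bound is the half-line estimate with $c=\frac1{16}$. The second follows from $\mathrm{dist}(x,J)\ge99K_1q$ and $G_h(y)\le1/(4|y|)$. If $\sqrt h\ge1600K_1q$, every time slice of $\Gamma_2$ has length at most $\sqrt h/4$, and $|J|\le\sqrt h/800$. Both bounds then follow from $G_s\le(2\pi s)^{-1/2}$ and $\gamma\le\frac14$.

Let $T$ be the minimum of $h$ and the exit time of $x+\beta$ from $(-A+7,A-7)$. Since $z\notin\Gamma_1$, we have $\bP(T<h)\le h/c_2^2$. By the minimality of $h$, for $0<s\le T$ the inequality $v(X_s)<\lambda$ forces $X_s\in\Gamma_1\cup\Gamma_2$. By \eqref{start}, \eqref{occ} and $v\ge-2$,
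$$\bE[v(X_T)\wedge1]\ge\frac{q^2}{10}-\frac{3q^2}{100}-3\bP(T<h),\qquad\bE T\ge h-6\bP(T<h).$$
Inserting these estimates into \eqref{vote} and using $9/c_2^2=\gamma$, we obtain
$$v(z)\ge\frac{7q^2}{100}-\frac{9h}{c_2^2}+h-(1-\gamma)h-2\kappa=\frac{7q^2}{100}-2\kappa>\lambda.$$
This contradiction completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{confine}]
By Theorem \ref{wp}, almost surely
\begin{equation}\label{top}
\sup_{R_L(z)}|u|=o(L^2)\quad\text{as }L\to\infty,\qquad\text{for every }z.
\end{equation}
Fix $z=(t,x)\notin N$, and take $z_0=z$ and $x'=x$ in Lemma \ref{key}. For large $k$, condition (a) holds by Theorem \ref{sparse}({\bf2}), and (b) holds by \eqref{top}. Condition (c) holds because $S_{L_k}(z')$ lies at negative times, where $v=p_*\ge1$. Since $z\notin N^k$, we conclude that $v(z)\ge1$.
\end{proof}

\section{Invariant probability measures}

The erosion of a droplet creates large amplitudes. We now show that they do not accumulate.

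\begin{thm}\label{moments}
Let $\eps$ be as in Theorem \ref{sparse}. Then $\sup_{z\in\R^2}\E|u(z)|^j<\infty$ for every $j\ge1$.
\end{thm}

\begin{proof}
Fix $z_0$ and put $\vartheta=\kappa/32$. Let $L=L_k$ satisfy $L^{-2}\le\omega$. Suppose that $R_L(z_0)$ contains no $L$-noisy point and that $|N\cap S_L(z_0)|\le\omega^2L^3$. We claim that
\begin{equation}\label{descent}
|p|\vee|m|\le\vartheta L^2\ \text{ on }S_L(z_0)\quad\Longrightarrow\quad|p|\vee|m|\le\vartheta(qL)^2\ \text{ on }S_{qL}(z_0).
\end{equation}

Rescale as in Lemma \ref{key}. Now $\lambda\le\omega$, and \eqref{ito} holds with error $\omega$. For $z\in S_{1/2}(0)$, apply Lemma \ref{core} to $w=m$, with $h=\lambda$, $c=\kappa$ and $\rho=\frac12$. Before the stopping time, $b_2\le1_N-\kappa$ by ({\bf B4}) and Theorem \ref{confine}. Since $\int_0^1\|G_s\|_2^2\,\d s\le1$, the Cauchy--Schwarz inequality gives
$$m(z)\le\lambda+\omega+\bE\int_0^T1_N(X_s)\,\d s\le\lambda+\omega+|N\cap S_1(0)|^{1/2}\le3\omega.$$
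In the same way, ({\bf B1}) gives $p,m\ge-2\omega$ on $S_{1/2}(0)$.

So $|m|\le3\omega$ on $S_{1/2}(0)$. By ({\bf B4}), $b_1=-\kappa$ at the points of this set where $p>(4\Lambda+1)\omega$. Apply Lemma \ref{core} to $w=p$, with $h=(4\Lambda+1)\omega$, $c=\kappa$ and $\rho=\frac14$. We obtain
$$p\le(4\Lambda+2)\omega\le5\Lambda\omega=\vartheta q^2\qquad\text{on }S_{1/4}(0).$$
This proves \eqref{descent}.

By \eqref{top}, the hypothesis of \eqref{descent} almost surely holds at all sufficiently large scales. Descending from such a scale and using Theorem \ref{sparse}({\bf4}), we find that
$$\P\big(|p(z_0)|\vee|m(z_0)|>\vartheta L_k^2\big)\le\sum_{i>k}C_jL_i^{-j}\qquad\text{whenever }L_k^{-2}\le\omega.$$
Here $j$ is arbitrary and $C_j$ does not depend on $z_0$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, {\rm({\bf1})} and {\rm({\bf2})}]
For the initial value $e_+$, assertion ({\bf1}) follows from Theorems \ref{sparse}({\bf3}), \ref{confine} and \ref{moments}. Exchanging the coordinates preserves $b$, ({\bf H1}) and ({\bf H2}). So ({\bf1}) also holds for $e_-$.

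Let $\|w\|_z$ be the sum of the supremum norm of $w$ and its $\frac14$-H\"older seminorm with respect to $d$, both taken over $S_1(z)$. Write the mild equation from time $t-2$, which is legitimate for all $t\in\R$ by our convention at negative times. On $S_1(t,x)$, the term coming from $u(t-2,\cdot)$ and its first derivatives are bounded by $C\int\e^{-|x-y|}|u(t-2,y)|\,\d y$. The other two terms are controlled by \eqref{holder}. Hence Theorem \ref{moments} implies $\sup_z\E\|u\|_z^4<\infty$. It follows that $\sup_{t\ge0}\E V(u_t)<\infty$, where
$$V(\xi)=\sum_{i\le0}\sum_{l\in\mathbb Z}\e^{2ri}(1+|l|)^{-2}\|\xi\|_{(i,l)}^4.$$
By the Arzel\`a--Ascoli theorem, the sublevel sets of $V$ are compact in $E$.

So the measures $T^{-1}\int_0^TP_t(e_\pm,\cdot)\,\d t$ are tight. Since $P_t$ is Feller, any limit point $\mu_\pm$ as $T\to\infty$ is invariant, by the Krylov--Bogoliubov theorem \cite{DZ}. These averages are translation invariant, and so are their limits. The bounds in ({\bf2}) follow from ({\bf1}) by the portmanteau theorem. Since $\alpha<\frac12$, we have $\mu_+\ne\mu_-$.
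\end{proof}

\appendix
\section{Appendix}

We record the well-posedness of \eqref{spde}. The argument is the usual one for stochastic heat equations, see \cite{Walsh}.

\begin{thm}\label{wp}
Assume {\rm({\bf H1})} and {\rm({\bf H2})}. For every $\xi\in E$, equation \eqref{spde} has a unique continuous mild solution $u^\xi$. Almost surely,
$$u^\xi(t,x)-(G_t*\xi(0,\cdot))(x)=O(1+|x|^{1/2}),$$
locally uniformly in $t\ge0$. The segments $u_t^\xi$ form a Feller Markov process on $E$.
\end{thm}

\begin{proof}
For a predictable field $f$, let
$$\mathcal I(f)(t,x)=\int_0^t\!\!\int_\R G_{t-s}(x-y)f(s,y)W(\d s,\d y),$$
extended by zero to negative times. If $|f|\le1$, the BDG inequality gives $\E|\mathcal I(f)(z)-\mathcal I(f)(z')|^j\le C_{j,T}\,d(z,z')^{j/2}$ for times up to $T$. By Kolmogorov's criterion,
\begin{equation}\label{holder}
\sup_{t\le T,\ x\in\R}\E\|\mathcal I(f)\|_{(t,x)}^4\le C_T.
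\end{equation}
For general $f$, the factorization formula with exponent $\frac15$, together with the H\"older and BDG inequalities, gives for $t\le T$
\begin{equation}\label{factor}
\sup_x\frac{\E\sup_{s\le t}|\mathcal I(f)(s,x)|^8}{(1+|x|)^8}\le C_T\int_0^t\sup_y\frac{\E|f(s,y)|^8}{(1+|y|)^8}\,\d s.
\end{equation}
Both estimates also hold with $W(\d s,\d y)$ replaced by $\d s\,\d y$. For fields $u$ and $u'$ with initial segments $\xi$ and $\xi'$,
$$\|u_s(\cdot,y)-u'_s(\cdot,y)\|_r\le(1+|y|)\|\xi-\xi'\|_E+\sup_{0\le s'\le s}|u(s',y)-u'(s',y)|.$$
So ({\bf H1}), \eqref{factor}, Picard iteration and Gronwall's lemma give existence and uniqueness, together with
\begin{equation}\label{dep}
\E\sup_{0\le s\le T}|u^\xi(s,x)-u^{\xi'}(s,x)|^8\le C_T(1+|x|)^8\|\xi-\xi'\|_E^8.
\end{equation}

The coefficients are bounded, so \eqref{holder} applies to $w^\xi(t,\cdot)=u^\xi(t,\cdot)-G_t*\xi(0,\cdot)$. Hence $\sum_{l\in\mathbb Z}(1+|l|)^{-2}\|w^\xi\|_{(t,l)}^4$ has bounded expectation, uniformly in $\xi$ and $t\le T$. This proves the growth bound and shows that $u^\xi_t\in E$. It also shows that the laws of $w^\xi$, $\xi\in E$, are tight in the space $\mathscr W_T$ of Section 2. Combined with \eqref{dep}, tightness implies that $u_t^{\xi'}\to u_t^\xi$ in probability in $E$ as $\xi'\to\xi$. This gives the Feller property. The Markov property follows from uniqueness and the independence of the time increments of $W$.
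\end{proof}

\end{document}
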